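\documentclass[a4paper,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
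\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Central extensions of quaternionic hyperbolic lattices]{Residually finite central extensions and characteristic classes of quaternionic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 2$, let $p$ be a prime, and let $\Gamma\subset\Sp(n,1)$ be a lattice whose quaternion algebra is a scalar extension of the rational quaternion algebra ramified at $p$ and $\infty$. We show that a subgroup of finite index in $\Gamma$ has a residually finite central extension by $\Z$ that does not virtually split. We also show that all characteristic classes of the associated quaternionic hyperbolic manifolds become divisible by any given power of $p$ on a finite cover. It follows that $\Gamma$ is not flexibly Hilbert--Schmidt stable.
\end{abstract}

\maketitle

Let $n\geq 2$ and let $\Gamma$ be a lattice in $\Sp(n,1)$. By \cite{Corlette} and \cite{GromovSchoen}, $\Gamma$ is arithmetic. Up to conjugacy and commensurability it is therefore the group of integral isometries of a hermitian form $h$ on $D^{n+1}$. Here $D$ is a totally definite quaternion algebra over a totally real field $F$, and $h$ has signature $(n,1)$ at one real place and is positive definite at the others. Li \cite{Li} showed that every cocompact $\Gamma$ has subgroups of finite index with nonzero second Betti number. A class of infinite order in $H^2(\Gamma,\Z)$ defines a central extension
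$$
0\to\Z\to\widetilde{\Gamma}\to\Gamma\to 1
$$
which splits over no subgroup of finite index. The question considered here is whether such a group $\widetilde{\Gamma}$ can be residually finite.

For $\Sp_{2g}(\Z)$ with $g\geq 2$ and the K\"ahler class, the corresponding extension is not residually finite, by a theorem of Deligne \cite{Deligne}. For cocompact arithmetic lattices of simple type in $\PU(n,1)$ and the K\"ahler class it is, as was shown by Stover and Toledo \cite{StoverToledo} and by Hill \cite{Hill}. Stover and Toledo treat many other classes as well. These positive results depend on subgroups of finite index with infinite abelianisation, which property~(T) rules out in $\Sp(n,1)$. As far as we know, the question has not been decided for any class of infinite order on any lattice in $\Sp(n,1)$.

Fix a prime $p$ and let $B$ be the quaternion algebra over $\Q$ ramified exactly at $p$ and $\infty$. We call $\Gamma$ \emph{supersingular at $p$} if
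$$
D\cong B\otimes_\Q F.
$$
Such lattices exist for all $n$, $p$, and $F$, and they are cocompact if and only if $F\neq\Q$. For example, the lattices defined by Hamilton's quaternions over any totally real field are supersingular at $2$.

\begin{thm}[see Thm.~\ref{thm:extension}]\label{thm:A}
Let $\Gamma\subset\Sp(n,1)$ be supersingular at $p$. There exist a subgroup $\Gamma_1\subset\Gamma$ of finite index and a class $\eta\in H^2(\Gamma_1,\Z)$ of infinite order such that
\begin{enumerate}
\item for every $k$, the class $\eta$ becomes divisible by $p^k$ on a subgroup of finite index,
\item the central extension of $\Gamma_1$ defined by $\eta$ is residually finite.
\end{enumerate}
\end{thm}

A similar question arises for characteristic classes. A real hyperbolic manifold of finite volume has a stably parallelisable finite cover \cite{DeligneSullivan}, \cite{Sullivan}. The Chern classes of a compact ball quotient cannot be killed by passing to covers, but in the situation of \cite{StoverToledo} they can be made divisible by any integer. We prove the following quaternionic counterpart.

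\begin{thm}[see Thm.~\ref{thm:classes}]\label{thm:B}
Let $\Gamma\subset\Sp(n,1)$ be torsionfree and supersingular at $p$, and let $M$ be the quotient of quaternionic hyperbolic space by $\Gamma$. For every $k$ there is a finite cover of $M$ on which all integral characteristic classes of positive degree of the $\Sp(n)\times\Sp(1)$-structure are divisible by $p^k$. If $p=2$, then all Stiefel--Whitney classes of positive degree vanish on a finite cover.
\end{thm}

The proofs replace the missing rational classes of degree one by torsion classes that come from geometry in characteristic $p$. A subgroup of finite index in $\Gamma$ acts on a power of the universal elliptic curve and preserves a line bundle whose cohomology lies in degree $4$. Restriction to the zero section yields a family of classes in $H^4(\Gamma)$. On every infinitesimal neighbourhood of a supersingular point, this restriction factors through a smaller abelian scheme on which the cohomology lies in degree $1$. Consequently, the classes die there on a subgroup of finite index. The Tate curve then relates the family to the characteristic classes. For Theorem~\ref{thm:A} we use an elliptic curve with complex multiplication in place of the universal one.

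Several of the ingredients are due to others. The series that we find on the Tate curve is a cochain version of the generating series of Kudla and Millson \cite{KudlaMillson}, whose constant term is an Euler class. The plan of relating this constant term to classes of degree one is taken from \cite{StoverToledo}, where it is credited to Bergeron. Kings and Sprang \cite{KingsSprang} used equivariant coherent cohomology of abelian schemes to construct integral cohomology classes of arithmetic groups. The line bundles attached to indefinite forms also appear in \cite{GKMP}.

Combining Theorem~\ref{thm:A} with a criterion of Ioana, Spaas, and Wiersma \cite{ISW} gives an application to stability.

\begin{thm}[see Thm.~\ref{thm:stability}]\label{thm:C}
A lattice $\Gamma\subset\Sp(n,1)$ which is supersingular at some prime is not flexibly Hilbert--Schmidt stable, and its full $C^*$-algebra does not have the local lifting property.
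\end{thm}

Nonvanishing of the second Betti number alone gives weaker conclusions: the global lifting property fails \cite[Cor.~E]{ISW}, and flexible stability would imply the existence of a non-hyperlinear central extension \cite{Dogon}.

\section{Preliminaries on equivariant cohomology of abelian schemes}

All base rings are commutative and noetherian, and all line bundles on abelian schemes are rigidified along the zero section. Let $A$ be an abelian scheme over $R$. A line bundle $L$ on $A$ has \emph{index} $r$ if on every geometric fibre it is nondegenerate, with cohomology in degree $r$ \cite[\S~16]{Mumford}. In this case $H^t(A,L)=0$ for $t\neq r$, and $H^r(A,L)$ is a finitely generated projective $R$-module whose formation commutes with base change.

We say that a group $G$ \emph{acts on $(A,L)$} if it acts on $A$ by automorphisms of the abelian scheme and $\gamma^*L\cong L$ for all $\gamma\in G$. Isomorphisms of rigidified line bundles are unique, so $L$ is then a $G$-equivariant sheaf. Its derived global sections form an object $C(A,L)$ of the derived category of $R[G]$-modules. Restriction to the zero section is a morphism $C(A,L)\to R$ in this category, with $G$ acting trivially on $R$. On equivariant cohomology \cite[Ch.~V]{Tohoku} it induces maps
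$$
\eps\colon H^t_G(A,L)=H^t(G,C(A,L))\to H^t(G,R).
$$
They are compatible with base change and with restriction to subgroups. If $\iota\colon A'\to A$ is a $G$-equivariant homomorphism, then $G$ acts on $(A',\iota^*L)$ and $\eps$ factors as
\begin{equation}\label{eq:factor}
H^t_G(A,L)\xrightarrow{\iota^*}H^t_G(A',\iota^*L)\xrightarrow{\eps}H^t(G,R).
\end{equation}
If $L$ has index $r$, then $H^r_G(A,L)=H^r(A,L)^G$. We write
$$
\theta\colon H^r(A,L)^G\to H^r(G,R)
$$
for the resulting $R$-linear map and call its values \emph{theta classes}.

\begin{lem}\label{lem:finite}
Let $R$ be a subring of $\C$ and let $G$ act on $(A,L)$, with $L$ of index $r$. Assume that every subgroup of finite index in $G$ has finite abelianisation. Then $G$ acts on $H^r(A,L)$ through a finite group.
\end{lem}
\begin{proof}
Since $H^r(A,L)$ is projective, we may assume $R=\C$. The theta group of $L$ is a central extension of a finite abelian group $K(L)$ by $\C^\times$, with nondegenerate commutator pairing. It acts on $H^r(A,L)$, and $\C^\times$ acts by homotheties. This representation has dimension $|K(L)|^{1/2}$ and is therefore irreducible \cite[\S\S~16, 23]{Mumford}.

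The group $G$ acts on the theta group by conjugation and fixes $\C^\times$ pointwise. There are only finitely many such automorphisms. By Schur's lemma, a subgroup of finite index in $G$ thus acts on $H^r(A,L)$ by a character. This character has finite order by assumption.
\end{proof}

The hypothesis on $G$ holds for groups with property~(T). In particular, it holds for lattices in $\Sp(n,1)$ and in simple Lie groups of real rank at least two \cite[Ch.~1 and \S~3.3]{BHV}.

The next lemma is the source of the subgroups in our theorems.

\begin{lem}\label{lem:index one}
Let $R$ be a finite ring and let $G$ act on $(A,L)$, with $L$ of index $1$. There is a subgroup $G'\subset G$ of finite index such that $\eps\colon H^t_{G'}(A,L)\to H^t(G',R)$ is zero for all $t$.
\end{lem}
\begin{proof}
Set $P=H^1(A,L)$, so that $C(A,L)\cong P[-1]$. The morphism $P[-1]\to R$ is the class of an extension
$$
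0\to R\to P'\to P\to 0
$$
of $R[G]$-modules. The module $P'$ is finite, so the subgroup $G'$ acting trivially on it has finite index. As $P$ is projective over $R$, the extension splits over $R$ and hence over $R[G']$. Thus $C(A,L)\to R$ vanishes in the derived category of $R[G']$-modules.
\end{proof}

Let $E$ be an elliptic curve over $R$. We normalise the Poincar\'e bundle $\cP$ on $E\times E$ so that its restriction $\cN$ to the diagonal has degree $2$. Up to a line bundle from the base, $\cN$ is $\cO_E(2[0])$. A \emph{diagonal lattice} is a pair $(\Lambda,\beta)$ with $\Lambda=\Z^m$ and $\beta$ a symmetric bilinear form given by a diagonal matrix with nonzero integer entries $c_1,\dots,c_m$. We attach to it
$$
A_\Lambda=E\otimes_\Z\Lambda=E^m,\qquad L_\beta=\cN^{c_1}\boxtimes\dots\boxtimes\cN^{c_m}.
$$
By the K\"unneth formula, the index of $L_\beta$ is the number of negative $c_s$. For a matrix $\gamma$ over $\End(E)$, let $\gamma^\dagger$ be obtained by transposing $\gamma$ and replacing each entry by its dual.

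\begin{lem}\label{lem:invariance}
If $\gamma\in\GL_m(\End(E))$ satisfies $\gamma^\dagger\beta\gamma=\beta$, then $\gamma^*L_\beta\cong L_\beta$. In particular, the orthogonal group $\Or(\Lambda)$ acts on $(A_\Lambda,L_\beta)$.
\end{lem}
\begin{proof}
Let $\cP_m$ be the external product of $m$ copies of $\cP$, viewed on $E^m\times E^m$. Then $L_\beta=(1,\beta)^*\cP_m$, and
$$
\gamma^*L_\beta=(\gamma,\beta\gamma)^*\cP_m\cong(1,\gamma^\dagger\beta\gamma)^*\cP_m
$$
by the defining property of the dual homomorphism.
\end{proof}

\section{On powers of supersingular elliptic curves}\label{sec:supersingular}

Choose generators $i,j$ of $B$ with
$$
i^2=-u,\qquad j^2=-v,\qquad ij=-ji,
$$
where $u$ and $v$ are positive integers, and let $\oo$ be the order with basis $1,i,j,ij$. Given integers $d_1<0<d_2,\dots,d_N$, consider the hermitian form
$$
h_0(x,y)=\sum_{s=1}^N d_s\bar{x}_sy_s
$$
on the right $B$-module $B^N$. We write $\Un(\oo)\subset\GL_N(\oo)$ for the group of its isometries preserving $\oo^N$.

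\begin{prop}\label{prop:supersingular}
Let $R$ be a finite ring in which $p$ is nilpotent, and let $E$ be an elliptic curve over $R$ with supersingular fibres. Let $S=E^g$, $g\geq 1$, be equipped with a unital ring homomorphism $\oo\to\End(S)$ and a relatively ample line bundle $\cM$. Set
$$
A=S^N,\qquad L=\cM^{d_1}\boxtimes\dots\boxtimes\cM^{d_N},
$$
and let $G\subset\Un(\oo)$ be a subgroup whose matrix action on $A$ preserves $L$. Then there is a subgroup $G'\subset G$ of finite index such that $\eps\colon H^t_{G'}(A,L)\to H^t(G',R)$ is zero for all $t$.
\end{prop}
\begin{proof}
We may assume that $R$ is local. We may also replace $R$ by a finite \'etale local extension, since $R$ is a direct summand of it as a module. We can thus arrange that all geometric endomorphisms of the closed fibre of $E$ are defined over the residue field. By Deuring's theorem they form an order in an algebra isomorphic to $B$.

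We now use Drinfeld's rigidity lemma \cite[Lemma~1.1.3]{Katz}. It states that for abelian schemes over $R$, reduction to the residue field is injective on homomorphisms and has cokernel killed by a power of $p$. In particular, the groups of homomorphisms over $R$ are torsionfree, and we may fix an identification $\End(E)\otimes\Q=B$.

The space $\Hom(E,S)\otimes\Q$ is a nonzero $B$-bimodule, with the left action coming from $S$ and the right action from $E$. The algebra $B\otimes_\Q B^{\mathrm{op}}$ is simple, with simple module $B$. So this bimodule is a sum of copies of $B$, and there is a nonzero $\iota\in\Hom(E,S)$ such that
$$
x\iota=\iota x\qquad\text{for all }x\in B.
$$
Let $\oo'=\oo\cap\End(E)$. This is an order in $B$, so $G_1=G\cap\GL_N(\oo')$ has finite index in $G$. The group $G_1$ acts on $E^N$, and $\iota^N\colon E^N\to A$ is $G_1$-equivariant.

On the closed fibre, $\iota$ is nonzero and hence finite. Therefore $\iota^*\cM$ has positive degree. Exactly one of the $d_s$ is negative, so
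$$
(\iota^N)^*L=(\iota^*\cM)^{d_1}\boxtimes\dots\boxtimes(\iota^*\cM)^{d_N}
$$
has index $1$. The assertion follows from Lemma~\ref{lem:index one} and \eqref{eq:factor}.
\end{proof}

\section{Theta classes of the Tate curve}

Let $\cR$ be the ring obtained from the polynomial ring $\Z[a_1,a_2,a_3,a_4,a_6]$ by inverting the discriminant of the general Weierstrass equation, and let $E$ be the elliptic curve over $\cR$ defined by that equation. Let $(\Lambda,\beta)$ be a diagonal lattice of signature $(m-r,r)$ with $r\geq 2$ and $m-r\geq 4$. Set
$$
W=H^r(A_\Lambda,L_\beta).
$$
Let $X$ be the contractible manifold of negative definite $r$-planes in $\Lambda_\R$, and let $\xi\to X$ be the tautological vector bundle, with a fixed orientation.

\begin{defn}
A subgroup $G\subset\Or(\Lambda)$ is \emph{small} if it is torsionfree, preserves the orientation of $\xi$, and acts trivially on $W$.
\end{defn}

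By Lemma~\ref{lem:finite}, applied to an embedding $\cR\subset\C$, there are small subgroups of finite index in $\Or(\Lambda)$. A small group $G$ acts freely and properly on $X$, and we write
$$
e\in H^r(G\backslash X,\Z)=H^r(G,\Z)
$$
for the Euler class of $G\backslash\xi$. For every $\cR$-algebra $R$ we have a map $\theta\colon W\otimes_\cR R\to H^r(G,R)$. If $p^kR=0$, then each $z\in H_r(G,\Z/p^k)$ defines a linear form
$$
\theta_z\colon W\otimes_\cR R\to R,\qquad w\mapsto\langle\theta(w),z\rangle.
$$
It is the base change of the corresponding form over $\cR/p^k$. In the same way, $z\in H_r(G,\Z)$ defines a form $\theta_z$ over every $\cR$-algebra.

\begin{prop}\label{prop:Tate}
Let $G$ be small and $z\in H_r(G,\Z/p^k)$. If $\theta_z$ vanishes over $\cR/p^k$, then $\langle e,z\rangle=0$.
\end{prop}
\begin{proof}
Let $R=(\Z/p^k)((q))$, regarded as an $\cR$-algebra by means of the Tate curve. Write $(A,L)$ for $(A_\Lambda,L_\beta)$ over $R$. We will construct $w\in H^r_G(A,L)=W\otimes_\cR R$ such that $\theta_z(w)$ is a power series with constant term $\langle e,z\rangle$.

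We first describe $H^r_G(A,L)$ analytically. As an adic space over $R$, the Tate curve is $\mathbb{G}_m^\an/q^\Z$; this is the generic fibre of the formal construction in \cite[Ch.~VII]{DeligneRapoport}. Hence $A^\an=T/q^\Lambda$ with $T=\mathbb{G}_m^\an\otimes\Lambda$. The ring of functions on $T$ is
$$
\cO(T)=\Big\{\sum_{\chi\in\Hom(\Lambda,\Z)}f_\chi t^\chi\ \colon\ f_\chi\in R,\quad \ord_q(f_\chi)/|\chi|\to\infty\text{ as }|\chi|\to\infty\Big\}.
$$
The map $H^*(A,L)\to H^*(A^\an,L^\an)$ is an isomorphism, and $\cO_T$ has no higher cohomology. For $k=1$, these statements are rigid GAGA \cite[\S~6.3]{Bosch} and Kiehl's Theorem~B \cite{Kiehl}. The general case follows by filtering the sheaves by the powers of $p$.

The function $(1-t)\prod_{a\geq 1}(1-q^at)(1-q^at^{-1})$ on $\mathbb{G}_m^\an$ has divisor $q^\Z$. Its square divided by $t$ satisfies $f(t)=qt^2f(qt)$. Multiplication by the latter function identifies the local sections of $\cN$ with the local solutions of this functional equation. So the pullback of $L$ to $T$ has a trivialisation in which $\lambda\in\Lambda$ acts by
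\begin{equation}\label{eq:action}
(\lambda f)(t)=q^{\beta(\lambda,\lambda)}\,t^{2\beta(\lambda,\cdot)}f(q^\lambda t).
\end{equation}
We scale it to agree with the rigidification at $t=1$. The rule $(\gamma f)(t)=f(\gamma^{-1}t)$ for $\gamma\in G$ extends \eqref{eq:action} to an action of $\Pi=\Lambda\rtimes G$. It descends to a $G$-equivariant structure on $L^\an$ which respects the rigidification. This is the given structure, because the global functions on $A^\an$ are constant. We conclude that
$$
H^r_G(A,L)=H^r(\Pi,\cO(T)),
$$
and that $\theta$ is restriction to $G$ followed by evaluation at $t=1$. The monomials
$$
f_\lambda=q^{\beta(\lambda,\lambda)}\,t^{2\beta(\lambda,\cdot)},\qquad\lambda\in\Lambda,
$$
satisfy $\mu f_\lambda=f_{\lambda+\mu}$ for $\mu\in\Lambda$ and $\gamma f_\lambda=f_{\gamma\lambda}$ for $\gamma\in G$.

Next, we write down a cocycle. The group $\Pi$ acts freely and properly on the contractible space $Y=\Lambda_\R\times X$, with $\Lambda$ translating the first factor. Its cohomology is therefore computed by the equivariant singular cochains on $Y$. For $x\in X$ let $\pr_x$ denote the orthogonal projection of $\Lambda_\R$ onto the plane $x$. These projections define a $G$-equivariant map
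$$
Y\to\xi,\qquad(y,x)\mapsto\pr_x(y).
$$
Represent the Thom class of $G\backslash\xi$ by an integral singular cocycle that vanishes on all simplices avoiding the zero section. Let $\tau$ be its pullback to $Y$, which is $G$-invariant. For a singular $r$-simplex $\sigma$ in $Y$, set
\begin{equation}\label{eq:cocycle}
\Theta(\sigma)=\sum_{\lambda\in\Lambda}\tau(\sigma-\lambda)f_\lambda.
\end{equation}

To check convergence, consider the positive definite forms
$$
|y|_x^2=\beta(y,y)-2\beta(\pr_xy,\pr_xy),\qquad x\in X.
$$
If $\tau(\sigma-\lambda)\neq 0$, then the image of $\sigma$ contains a point $(y,x)$ with $\pr_x\lambda=\pr_xy$. This image is compact, so
$$
\beta(\lambda,\lambda)=|\lambda|_x^2-2|\pr_xy|_x^2\geq c|\lambda|^2-c'
$$
with constants $c,c'>0$ depending only on $\sigma$. Hence $\Theta(\sigma)\in\cO(T)$. The transformation rules for the $f_\lambda$ show that $\Theta$ is $\Pi$-equivariant, and $\Theta$ is a cocycle because $\tau$ is. Let $w$ be its class.

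The class $\theta(w)$ is represented by the $G$-invariant cocycle
$$
\sigma\mapsto\sum_{\lambda\in\Lambda}\tau(\sigma-\lambda)q^{\beta(\lambda,\lambda)}
$$
on $\{0\}\times X$. Here a vector $\lambda$ can contribute only if it is orthogonal to some $x\in X$. Since the orthogonal complement of $x$ is positive definite, each $\lambda\neq 0$ contributes a multiple of a positive power of $q$. The term $\lambda=0$ is the restriction of the Thom cocycle to the zero section, which represents $e$. Thus
$$
\theta_z(w)\in\langle e,z\rangle+q\,(\Z/p^k)[[q]].
$$
By hypothesis $\theta_z(w)=0$, and the proposition follows.
\end{proof}

\section{The divisibility of characteristic classes}\label{sec:classes}

Let $\Gamma\subset\Sp(n,1)$ be supersingular at $p$, with $F$, $D=B\otimes_\Q F$, and $h$ as in the introduction. We begin by placing $\Gamma$ in the setting of Section~\ref{sec:supersingular}.

Choose an orthogonal basis of $V=D^{n+1}$ and let $V_0$ be its $F$-span. Then $h$ is an $F$-valued symmetric form on $V_0$, and $V=V_0\otimes_\Q B$. The rational form $\Tr_{F/\Q}h$ on $V_0$ has signature $(N-1,1)$, where
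$$
N=(n+1)[F:\Q]\geq 3.
$$
Choose a $\Q$-basis of $V_0$ in which this form is diagonal, with integer entries $d_1<0<d_2,\dots,d_N$. This basis identifies $V$ with $B^N$, and the $B$-valued form $\Tr_{F/\Q}h$ with $h_0$. Since $\Gamma$ is arithmetic, a torsionfree subgroup of finite index lies in $\Un(\oo)$. Such a subgroup has a finite classifying space \cite{BorelSerre}.

\begin{thm}\label{thm:classes}
Assume that $\Gamma$ is torsionfree, and set $K=\Sp(n)\times\Sp(1)$. For every $k$ there is a subgroup $\Gamma'\subset\Gamma$ of finite index such that the classifying map of the principal $K$-bundle
$$
\Gamma'\backslash\Sp(n,1)\to M'=\Gamma'\backslash\Sp(n,1)/K
$$
induces the zero map $H^t(BK,\Z/p^k)\to H^t(M',\Z/p^k)$ for all $t>0$.
\end{thm}
\begin{proof}
We may assume $\Gamma\subset\Un(\oo)$. Let $\Lambda=\oo^N$ and let $\beta$ be the real part of $h_0$. In the basis given by $1,i,j,ij$ in each coordinate, this is a diagonal lattice of signature $(4N-4,4)$, and $\Un(\oo)\subset\Or(\Lambda)$. After passing to a subgroup of finite index, we may assume that $\Gamma$ is small. Note that
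$$
A_\Lambda=S^N,\qquad L_\beta=\cM^{d_1}\boxtimes\dots\boxtimes\cM^{d_N},
$$
where $S=E\otimes_\Z\oo$ carries the action of $\oo$ by left multiplication and $\cM=\cN\boxtimes\cN^u\boxtimes\cN^v\boxtimes\cN^{uv}$.

Let $Z$ be the intersection of the images of the maps
$$
H_4(\Gamma',\Z/p^k)\to H_4(\Gamma,\Z/p^k),
$$
taken over all subgroups $\Gamma'$ of finite index. The target is finite and these subgroups are closed under finite intersections. So we can fix one $\Gamma'$ whose image is $Z$.

Let $z\in Z$. We claim that $\theta_z=0$ over $R=\cR/p^k$. Choose a maximal ideal $\mm\subset R$ at which $E$ is supersingular. For each $a\geq 1$ the ring $R/\mm^a$ is finite. By Prop.~\ref{prop:supersingular}, all theta classes in $H^4(\Gamma,R/\mm^a)$ vanish on some subgroup of finite index. Since $z$ comes from the homology of that subgroup, they pair to zero with $z$. Hence $\theta_z$ takes values in $\bigcap_a\mm^a$.

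By Krull's intersection theorem, each element of $\bigcap_a\mm^a$ is killed by an element of $1+\mm$. But $\cR$ is $p$-torsionfree and $\cR/p$ is a domain, so all zero divisors of $R$ lie in $pR\subset\mm$. Thus $\bigcap_a\mm^a=0$, which proves the claim.

Prop.~\ref{prop:Tate} now gives $\langle e,z\rangle=0$ for all $z\in Z$. As $\Z/p^k$ is self-injective,
$$
H^4(\Gamma',\Z/p^k)=\Hom(H_4(\Gamma',\Z/p^k),\Z/p^k).
$$
So $e$ vanishes modulo $p^k$ on $\Gamma'$.

It remains to pass from $e$ to the other classes. The standard representations of $\Sp(n)$ and $\Sp(1)$ define complex vector bundles $\xi_+$ and $\xi_-$ on $M'$, of ranks $2n$ and $2$. Their Chern classes generate the image of the ring $H^*(BK,\Z/p^k)$. A negative quaternionic line at the indefinite place of $h$ is a negative $4$-plane in $\Lambda_\R$. This defines an equivariant map from quaternionic hyperbolic space to $X$, under which $\xi$ pulls back to $\xi_-$. Therefore the total Chern class of $\xi_-$ is $1\pm e$, which is $1$ modulo $p^k$.

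The bundle $\xi_+\oplus\xi_-$ is flat. A flat complex vector bundle on a finite complex becomes trivial on a finite cover \cite{DeligneSullivan}. After shrinking $\Gamma'$ accordingly, $c(\xi_+)=c(\xi_-)^{-1}$ is also $1$ modulo $p^k$.
\end{proof}

An integral class is divisible by $p^k$ precisely when its reduction modulo $p^k$ vanishes, and the tangent bundle of $M'$ is associated with the principal $K$-bundle. So this proves Theorem~\ref{thm:B}.

\section{The construction of residually finite extensions}

We keep the notation of the first part of Section~\ref{sec:classes}. Let $\Lambda_1=\Z[j]^N\subset\oo^N$, and let $\beta_1$ be the real part of $h_0$ on $\Lambda_1$. In the basis given by $1,j$ in each coordinate, $\beta_1$ is diagonal with entries $d_s$ and $vd_s$. Its signature is $(2N-2,2)$, and
$$
\Un(\oo)\cap\GL_N(\Z[j])\subset\Or(\Lambda_1).
$$
We will detect our cohomology class on the following subgroup.

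\begin{lem}\label{lem:surface}
Assume that $\Gamma\subset\Un(\oo)$ is torsionfree. There is a closed orientable surface group $\Sigma\subset\Gamma\cap\GL_N(\Z[j])$ which is small in $\Or(\Lambda_1)$ and whose Euler class satisfies $\langle e,[\Sigma]\rangle\neq 0$.
\end{lem}
\begin{proof}
The space $V_1=V_0\otimes_\Q\Q(j)=\Lambda_1\otimes\Q$ is a hermitian space of dimension $n+1$ over the CM field $F(j)$. We first find an anisotropic plane $P\subset V_1$ which has signature $(1,1)$ at the indefinite place. If $F\neq\Q$, any plane of this signature will do, since it is definite at another place.

If $F=\Q$, choose $x\in V_1$ with $h(x,x)<0$. Its orthogonal complement is positive definite of dimension $n\geq 2$ over $\Q(j)$. As a rational quadratic space it has dimension at least $4$, and so it represents all positive rational numbers. Choose $y$ in it such that $-h(y,y)/h(x,x)$ is positive and not a norm from $\Q(j)$. Then $x$ and $y$ span an anisotropic plane $P$.

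Let $\SU(P)$ act trivially on the orthogonal complement of $P$ in $V_1$, and extend this action $D$-linearly to $V$. Its intersection with $\Gamma$ is a torsionfree arithmetic lattice in $\SU(1,1)$, which is cocompact because $P$ is anisotropic. Its elements have matrix entries in $\oo\cap\Q(j)=\Z[j]$. Let $\Sigma$ be a small subgroup of finite index in this lattice. On the quotient of the complex hyperbolic line by $\Sigma$, the bundle $\xi$ pulls back to the tautological complex line bundle. Its degree is, up to sign, half the Euler characteristic of the surface, and is therefore nonzero.
\end{proof}

\begin{thm}\label{thm:extension}
Let $\Gamma\subset\Sp(n,1)$ be supersingular at $p$. After replacing $\Gamma$ by a subgroup of finite index, there is a class $\eta\in H^2(\Gamma,\Z)$ of infinite order such that
\begin{enumerate}
\item for every $k$, the reduction of $\eta$ modulo $p^k$ vanishes on a subgroup of finite index,
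\item the central extension $\widetilde{\Gamma}$ with class $\eta$ is residually finite and splits over no subgroup of finite index.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $\Gamma\subset\Un(\oo)$ is torsionfree. Choose $\Sigma$ as in Lemma~\ref{lem:surface} and set $z=[\Sigma]\in H_2(\Sigma,\Z)$.

Our first task is to choose an elliptic curve. Apply Prop.~\ref{prop:Tate} to $\Lambda_1$ and $\Sigma$, with $k$ so large that $p^k$ does not divide $\langle e,z\rangle$. It shows that the linear form $\theta_z$ over $\cR$ is nonzero. It therefore remains nonzero at all points of a dense open subset of the irreducible variety $\operatorname{Spec}(\cR\otimes\overline{\Q})$. The elliptic curves with complex multiplication by some order in $\Q(i)=\Q(\sqrt{-u})$ fall into infinitely many isomorphism classes, and each class is a hypersurface in this variety. Their union is Zariski dense. So there is such a curve $E$ over $\overline{\Q}$ for which $\theta_z\neq 0$.

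Choose a number field $F'$ over which $E$ and its endomorphisms are defined and over which $E$ has good reduction everywhere. We regard $E$ as an elliptic curve over $R=\cO_{F'}\otimes\Z_{(p)}$. The field $\Q(i)$ embeds in $B$, so $p$ does not split in it. By Deuring's criterion, all closed fibres of $E$ are supersingular. Write $(A,L)$ for $(A_{\Lambda_1},L_{\beta_1})$ over $R$. The projective module $H^2(A,L)$ is contained in its base change to $\overline{\Q}$ and spans it. Hence $\Sigma$ acts trivially on it, and there exists $w\in H^2(A,L)$ with
\begin{equation}\label{eq:nonzero}
\langle\theta(w),[\Sigma]\rangle\neq 0\quad\text{in }R.
\end{equation}

Next, we extend the action of $\Sigma$ on $(A,L)$ to $\Gamma$. Replace $i$ by a positive integer multiple so that $\Z[i]\subset\End(E)$. This replaces $\oo$ by a suborder, and we replace $\Gamma$ by its intersection with the new group $\Un(\oo)$. Neither $\Lambda_1$ nor $\Sigma$ is affected. The order $\oo$ is a free right $\Z[i]$-module with basis $1,j$. Left multiplication thus gives a homomorphism
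$$
\oo\to\mathrm{M}_2(\Z[i])\subset\End(S),\qquad S=E^2.
$$
In this way $\Gamma$ acts on $A=S^N$ through its action on $\oo^N=\Lambda_1\otimes\Z[i]$. On $\Sigma$ this is the previous action.

Take the first component of $h_0$ in the decomposition $B=\Q(i)\oplus\Q(i)j$. This is a $\Gamma$-invariant hermitian form on $\Lambda_1\otimes\Q(i)$ with Gram matrix $\beta_1$. Since conjugation on $\Z[i]$ takes an endomorphism of $E$ to its dual, we get $\gamma^\dagger\beta_1\gamma=\beta_1$ for all $\gamma\in\Gamma$. By Lemma~\ref{lem:invariance}, $\Gamma$ acts on $(A,L)$. Moreover,
$$
L=\cM^{d_1}\boxtimes\dots\boxtimes\cM^{d_N}\qquad\text{with }\cM=\cN\boxtimes\cN^v.
$$

By Lemma~\ref{lem:finite}, we may pass to a subgroup of finite index and assume that $\Gamma$ fixes $w$. Intersecting $\Sigma$ with this subgroup multiplies \eqref{eq:nonzero} by a positive integer. We obtain a class
$$
\theta(w)\in H^2(\Gamma,R)
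$$
whose value on $[\Sigma]$ is nonzero. By Prop.~\ref{prop:supersingular}, applied over the finite ring $R/p^k$, its reduction modulo $p^k$ vanishes on a subgroup of finite index, for every $k$.

The ring $R$ is a free $\Z_{(p)}$-module of finite rank. Choose a $\Z_{(p)}$-linear map $R\to\Z_{(p)}$ which does not annihilate \eqref{eq:nonzero}, and apply it to $\theta(w)$. The result lies in $H^2(\Gamma,\Z_{(p)})=H^2(\Gamma,\Z)\otimes\Z_{(p)}$. After multiplication by an integer prime to $p$, it is the image of a class $\eta\in H^2(\Gamma,\Z)$. This class satisfies $(1)$. It has infinite order because $\langle\eta,[\Sigma]\rangle\neq 0$.

Finally, let $\zeta$ generate the kernel of $\widetilde{\Gamma}\to\Gamma$. By $(1)$, the group $\widetilde{\Gamma}/\langle\zeta^{p^k}\rangle$ has a subgroup of finite index of the form $\Gamma'\times\Z/p^k$ with $\Gamma'\subset\Gamma$. It is therefore residually finite. The subgroups $\langle\zeta^{p^k}\rangle$ have trivial intersection, so $\widetilde{\Gamma}$ is residually finite as well. If the extension split over a subgroup of finite index, then $\eta$ would be killed by that index, which is impossible.
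\end{proof}

\section{An application to Hilbert--Schmidt stability}

Let $\|\cdot\|_2$ denote the normalised Hilbert--Schmidt norm on matrices. An \emph{asymptotic homomorphism} of a countable group $G$ is a sequence of maps $\varphi_k\colon G\to\Un(m_k)$ with
$$
\|\varphi_k(g)\varphi_k(g')-\varphi_k(gg')\|_2\to 0\qquad\text{for all }g,g'\in G.
$$
The group $G$ is \emph{flexibly Hilbert--Schmidt stable} if for each such sequence there are homomorphisms $G\to\Un(m'_k)$, with $m'_k\geq m_k$ and $m'_k/m_k\to 1$, whose upper left $m_k\times m_k$ corners $\psi_k$ satisfy $\|\varphi_k(g)-\psi_k(g)\|_2\to 0$ for all $g\in G$. For the local lifting property we refer to \cite[\S~2]{ISW}.

We need the following result of Ioana, Spaas, and Wiersma \cite[Thm.~A and the discussion of stability in \S~1]{ISW}. Suppose that $G$ has property~(T) and admits finite-dimensional projective unitary representations $\pi_k$ whose cocycles tend to $1$ pointwise but are not coboundaries. Then $C^*(G)$ does not have the local lifting property. Furthermore, there are no unital completely positive maps $\psi_k$ from $C^*(G)$ to the corresponding matrix algebras with $\|\pi_k(g)-\psi_k(g)\|_2\to 0$ for all $g\in G$.

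\begin{thm}\label{thm:stability}
Let $\Gamma\subset\Sp(n,1)$ be supersingular at $p$. Then $\Gamma$ is not flexibly Hilbert--Schmidt stable, and $C^*(\Gamma)$ does not have the local lifting property.
\end{thm}
\begin{proof}
Choose a subgroup $G\subset\Gamma$ of finite index and a class $\eta\in H^2(G,\Z)$ as in Thm.~\ref{thm:extension}. Represent $\eta$ by an integral cocycle $c$, and set
$$
c_k=\exp(2\pi\sqrt{-1}\,c/p^k).
$$
These cocycles tend to $1$ pointwise. For large $k$ they are not coboundaries, since $\eta$ is nonzero on an integral homology class. By part $(1)$ of Thm.~\ref{thm:extension}, $c_k$ is a coboundary on a subgroup of finite index. That subgroup thus has a one-dimensional projective representation with cocycle $c_k$. Inducing it gives a finite-dimensional projective unitary representation $\pi_k$ of $G$ with cocycle $c_k$. So the result just quoted applies to $G$. The local lifting property passes to subgroups \cite[\S~1]{ISW}, and hence it fails for $\Gamma$.

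Let $t_1=1,t_2,\dots,t_l$ represent $\Gamma/G$. For $\gamma\in\Gamma$ let $\varphi_k(\gamma)$ be the block matrix whose block in position $(a,b)$ is $\pi_k(t_a^{-1}\gamma t_b)$ if $t_a^{-1}\gamma t_b\in G$, and zero otherwise. Then $(\varphi_k)$ is an asymptotic homomorphism of $\Gamma$. If $\Gamma$ were flexibly stable, it would be approximated by corners of unitary representations. Restricting to $G$ and compressing to the first block, we would obtain unital completely positive maps approximating the $\pi_k$, because the number $l$ of blocks is fixed. This contradicts the quoted result.
\end{proof}

Two questions are left open by these arguments. We do not know whether every central extension by $\Z$ of a supersingular lattice is residually finite; for cocompact congruence lattices of simple type in $\PU(n,1)$ with $n\geq 4$, this is proved in \cite{StoverToledo}. We also obtain no divisibility by primes $p$ for which $D\not\cong B\otimes_\Q F$, because the abelian scheme of index one in Prop.~\ref{prop:supersingular} is then unavailable. In particular, our method does not apply when $F=\Q$ and $D$ ramifies at more than one finite prime.

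\end{document}
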